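\documentclass[10pt]{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}

\title[Ranks of sparse integer matrices]{Ranks of sparse integer matrices and their approximation in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

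\begin{abstract}
We give a randomised approximation scheme for the rank of a sparse matrix with small integer entries. It needs no assumption on the condition number. It runs in truly subquadratic time for all such matrices, and in nearly linear time if the support has bounded arboricity. In the latter case it also finds a nearly maximal family of linearly independent rows, and this family is well conditioned. We derive applications to Betti numbers of simplicial complexes, to linear systems and to generic rigidity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Computing the rank of a sparse matrix is a basic task in algorithmic algebra and topology, and the best known running time has been quadratic for forty years. It has been an open problem whether an approximation of the rank can be obtained faster. In this article we show that it can, for all sparse matrices with small integer entries. For a large class of them we reach nearly linear time and also exhibit the independent rows.

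Let $A$ be a matrix of rank $r$ with $m$ non-zero entries. The quadratic bound goes back to the black box method of Wiedemann~\cite{wiedemann}. Cheung, Kwok and Lau~\cite{ckl} compute $r$ with $\tO(m+\min\{r^\omega,rm\})$ field operations, where $\omega$ is the exponent of matrix multiplication, and they find $r$ independent rows with $\tO(m+r^\omega)$ operations. Bafna and Vyas~\cite{bv} conjecture that quadratic time is necessary for the exact rank of sparse real matrices.

The natural route to an approximation is spectral: one counts the singular values above a threshold. Friedman~\cite{friedman} used the spectrum of the Laplacian to compute Betti numbers, at a cost that depends on the smallest non-zero eigenvalue. This eigenvalue may be exponentially small. Musco, Netrapalli, Sidford, Ubaru and Woodruff~\cite{mnsuw} removed the condition number from the approximation of $\sum_i\sigma_i(A)^p$ for each $p>0$. As pointed out in~\cite[Section~1]{bv}, their method gains nothing for $p=0$, which is the case of the rank.

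The closest earlier result is due to Elek~\cite{elek}. Building on L\"uck's approximation theorem~\cite{lueck}, he estimates the Betti numbers of a complex with $n$ vertices and bounded vertex degrees up to an additive error $\eps n$, in constant time. His argument applies to matrices with bounded integer entries and boundedly many of them in every row and in every column. It yields a number, and does not produce independent rows.

From now on, $A$ denotes an integer matrix, given as the list of its $m\ge3$ non-zero entries, all of absolute value at most $M$. Ranks are taken over $\mathbb Q$, and $0<\eps\le 1/2$. Time is counted in bit operations of a random access machine, and $\tO$ hides a fixed power of $\log m$. \emph{With high probability} means with probability at least $1-m^{-c}$, for any constant $c$ chosen in advance.

\begin{definition}
Let $d\ge 1$. The matrix $A$ is \emph{uniformly $d$-sparse} if every submatrix with $p$ rows and $q$ columns has at most $d(p+q)$ non-zero entries.
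\end{definition}

This holds if the bipartite graph of non-zero entries has arboricity at most $d$. In particular, it holds if every row has at most $d$ non-zero entries, with no restriction on the columns, and vice versa.

\begin{definition}
A submatrix $C$ of $A$ is \emph{$\kappa$-regular} if all eigenvalues of $CC^T$ lie between $(\kappa\log m)^{-1}$ and $\kappa$.
\end{definition}

The rows of $A$ that meet a $\kappa$-regular submatrix are linearly independent. We can now state the main result, whose proof is completed in Subsection~\ref{sub: conclusion}. Below, $c_0\ge1$ denotes a suitable absolute constant.

\begin{theorem}\label{thm: main}
Let $A$ be uniformly $d$-sparse, and let $\kappa=(dM/\eps)^{c_0/\eps^2}$. There is a randomised algorithm that, given $A$, $d$ and $\eps$, runs in time $\tO(\kappa m)$ and finds with high probability a $\kappa$-regular submatrix with at least $(1-\eps)\rk(A)$ rows.
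\end{theorem}

For fixed $\eps$ the running time is nearly linear if $d$ and $M$ are polylogarithmic in $m$, and it is $m^{1+o(1)}$ if they are $m^{o(1)}$. Note that the error is relative to the rank, which may be much smaller than the size of $A$. Without any assumption on the support we obtain the following.

\begin{theorem}\label{thm: general}
Let $A$ be an arbitrary integer matrix.
\begin{enumerate}
\item[$(i)$] The conclusion of Theorem~\ref{thm: main} holds with $d$ replaced by $m/\rk(A)$. This number need not be known, and the time bound holds with high probability.
\item[$(ii)$] Fix $\eps$, put $\alpha=\eps^2/(6c_0)$, and assume $M\le m^\alpha$. Then a number between $(1-\eps)\rk(A)$ and $\rk(A)$ can be computed with high probability in time $O(m^{2-\alpha})$.
\end{enumerate}
\end{theorem}

To our knowledge, no truly subquadratic algorithm was known that approximates the rank of all sparse $\{0,1\}$-matrices within any constant factor. The restriction to small integer entries is essential for our method. We obtain no improvement for entries of arbitrary polynomial size, for dense matrices, or over small finite fields, and the conjecture of Bafna and Vyas on the exact rank is not affected.

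Let us describe the proof and the origin of its tools. The arithmetic input is L\"uck's observation~\cite{lueck} that an integer matrix of small norm has few small non-zero singular values. We apply it after passing to a subset of the coordinates, which preserves integrality; Petersen, Sauer and Thom~\cite{pst} use such a compression to treat non-uniform lattices.

In Section~\ref{sec: selection} we select about $\rk(A)$ rows that span almost all of the row space. We alternate between sampling and filtering, as in parallel greedy algorithms~\cite{kmvv}. The filter uses regularised leverage scores. We estimate them by random projections, following~\cite{ss-sparse}, and we control them by a determinant, as in~\cite{cmp}. In Section~\ref{sec: deletion} we delete a small fraction of the selected rows so that no small singular value remains. This is a form of restricted invertibility~\cite{bt,ss-restricted}. We achieve it in nearly linear time, by about $\log^*m$ rounds of sampling.

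Section~\ref{sec: applications} contains applications. One of them extends the approximation of Betti numbers to complexes with unbounded vertex degrees.

\begin{corollary}\label{cor: betti}
Fix $k$ and $\eps$. Let $X$ be a finite simplicial complex with $f_j$ simplices of dimension $j$, and let $\beta_k$ be its $k$-th rational Betti number. In time $\tO(f_k+f_{k+1})$ one can compute a number $b$ that satisfies, with high probability,
\[ \beta_k\le b\le\beta_k+\eps(f_k-\beta_k).\]
\end{corollary}

\section{Arithmetic and algorithmic preliminaries}

Vectors are written as columns, and $\le$ between symmetric matrices refers to the positive semidefinite order.

\subsection{Small eigenvalues of integer matrices}

The product of the non-zero eigenvalues of a positive semidefinite integer matrix is, up to sign, a non-zero coefficient of its characteristic polynomial. So it is at least $1$. We need two consequences. The first is the estimate from~\cite{lueck}.

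\begin{lemma}\label{lem: lueck}
Let $\Lambda>1$, and let $C$ be an integer matrix with $\|C\|^2\le\Lambda$. Then $CC^T$ has at most $\eps\rk(C)$ eigenvalues in $(0,\Lambda^{-1/\eps}]$.
\end{lemma}

\begin{proof}
If there are $k$ of them, then $1\le\Lambda^{-k/\eps}\Lambda^{\rk(C)}$.
\end{proof}

\begin{lemma}\label{lem: width}
Let $a_1,\dots,a_r\in\Z^n$ be linearly independent with $\|a_i\|^2\le L$. Let $W\subset\R^n$ be a subspace with $\dist(a_i,W)^2\le(2L)^{-1/\eps}$ for all $i$. Then $\dim W\ge(1-\eps)r$.
\end{lemma}

\begin{proof}
Put $\vartheta=(2L)^{-1/\eps}$ and $s=\dim W$. We may assume $s<r$. Let $\lambda_1\ge\dots\ge\lambda_r$ be the non-zero eigenvalues of $B=\sum_ia_ia_i^T$. Their sum is at most $rL$. If $P$ is the orthogonal projection onto $W$, then $\tr(PB)\le\lambda_1+\dots+\lambda_s$. Hence
\[ \lambda_{s+1}+\dots+\lambda_r\le\tr\bigl((\id-P)B\bigr)\le r\vartheta.\]
The inequality of arithmetic and geometric means gives
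\[ 1\le\lambda_1\cdots\lambda_r\le\Bigl(\frac{rL}{s}\Bigr)^s\Bigl(\frac{r\vartheta}{r-s}\Bigr)^{r-s}\le(2L)^r\vartheta^{r-s}.\]
Here the first factor is $1$ if $s=0$, and we used $(r/s)^s(r/(r-s))^{r-s}\le2^r$. It follows that $r-s\le\eps r$.
\end{proof}

\subsection{Estimating norms}

The next lemma is standard.

\begin{lemma}\label{lem: sketch}
Let $Y$ be a real matrix, and let $v_1,\dots,v_N$ be vectors with $N\le m^{O(1)}$. From $O(\log m)$ products $Y^Tg$ with random sign vectors $g$, and their inner products with the $v_i$, one obtains numbers $y_i$ such that with high probability
\[ \tfrac12\|Yv_i\|^2\le y_i\le2\|Yv_i\|^2\quad\text{for all $i$.}\]
\end{lemma}

\begin{proof}
The random variable $\langle Y^Tg,v_i\rangle^2$ has mean $\|Yv_i\|^2$ and variance at most $2\|Yv_i\|^4$. By Chebyshev's inequality, the average of $32$ independent copies lies in the required range with probability at least $3/4$. Take the median of $O(\log m)$ such averages.
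\end{proof}

\begin{remark}\label{rem: ideal}
We always analyse the idealised algorithm in which every estimate $y_i$ outside the stated range is replaced by the true value. The lemma is invoked $m^{O(1)}$ times, so the idealised algorithm and the actual one agree with high probability.
\end{remark}

\section{Selecting an almost spanning family of rows}\label{sec: selection}

The core of the paper is the following special case of Theorem~\ref{thm: main}. We will apply it to submatrices of $A$, so $m$ is only an upper bound here.

\begin{theorem}\label{thm: short}
Consider an integer matrix of rank $r$ with at most $m$ non-zero entries, whose rows $a_1,\dots,a_N\in\Z^n$ satisfy $\|a_i\|^2\le L$, where $L\ge1$. For some $\kappa=(L/\eps)^{O(1/\eps^2)}$ one can find in time $\tO(\kappa m)$, with high probability, a $\kappa$-regular submatrix with at least $(1-\eps)r$ rows.
\end{theorem}

It suffices to find $(1-O(\eps))r$ rows. We may therefore assume that $L$ and $1/\eps$ are powers of $4$, with $\eps\le1/64$. We discard all zero rows and zero columns.

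Each row has at most $L$ non-zero entries. The supports of $r$ independent rows cover all columns, so $n\le Lr$. If $n<L/\eps^2$, Gaussian elimination finds $r$ independent rows in time $\tO(m)\cdot(L/\eps)^{O(1)}$. Their Gram matrix has determinant at least $1$ and trace at most $rL$, so its eigenvalues lie between $(rL)^{-r}$ and $rL$. This detects and settles the case $r<\eps^{-2}$. Until the end of the proof of Theorem~\ref{thm: short} we work in the following situation.

\begin{setup}\label{setup}\normalfont
We have $\eps^{-2}\le r\le N\le m$, and we put
\[ \Lambda=L^2/\eps,\qquad\theta=\Lambda^{-2/\eps},\qquad\tau=\Lambda^{3/\eps^2},\qquad\delta=\theta/\tau.\]
These numbers are integral powers of $4$, and
\begin{equation}\label{eq: parameters}
16\theta\le(2L)^{-1/\eps},\qquad 2\Lambda/\delta\le\tau^{1+\eps}.
\end{equation}
A computation is called \emph{fast} if it takes time $\tO(m)\cdot\Lambda^{O(1/\eps^2)}$.
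\end{setup}

\subsection{Regularised leverage scores}

Let $T$ be a list of rows, with repetitions allowed. We define
\[ B_T=\sum_{a\in T}aa^T,\qquad D_T=\id+\frac{\eps}{L}\diag(B_T),\qquad R_T=\delta D_T+B_T,\]
where $\diag$ denotes the diagonal part. The \emph{score} of a vector $a$ is
\[ \ell_T(a)=a^TR_T^{-1}a.\]
A column may meet very many rows of $T$, so $B_T$ may have a large norm. The second summand of $D_T$ compensates for this. Indeed, $aa^T\le L\diag(aa^T)$ for every row $a$ by the Cauchy--Schwarz inequality, and $\tr B_T\le L|T|$. Thus
\begin{equation}\label{eq: D}
B_T\le L\diag(B_T)\le\Lambda D_T,\qquad \tr(D_T-\id)\le\eps|T|.
\end{equation}
Appending a row $a$ to $T$ increases $R_T$ by at least $aa^T$. Hence no score increases, and $\det R_T$ is multiplied by at least $1+\ell_T(a)$. Moreover, $\ell_T(a)\le1$ for $a\in T$.

\begin{lemma}\label{lem: scores}
Let $|T|=O(m/\eps)$. There is a fast computation of numbers $\tilde\ell_i$ such that, with high probability, $\frac14\ell_T(a_i)\le\tilde\ell_i\le2\ell_T(a_i)$ for all $i\in\{1,\dots,N\}$.
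\end{lemma}

\begin{proof}
Write $R=R_T$. Round the diagonal entries of $D_T$ up to powers of $2$, and call the result $D$. By~\eqref{eq: D} we have $\frac\delta2D\le R\le2\Lambda D$. The matrix $X=\id-(2\Lambda D)^{-1}R$ is self-adjoint for the inner product defined by $R$, and its spectrum lies in $[0,1-\delta/(4\Lambda)]$. For $q=8\Lambda/\delta$, the spectrum of $X^q$ thus lies in $[0,1/4]$. Consider the symmetric matrix
\[ Z=\sum_{j=0}^{q-1}X^j(2\Lambda D)^{-1}=(\id-X^q)R^{-1}.\]
It satisfies $\frac12\ell_T(a)\le(Za)^TR(Za)\le\ell_T(a)$ for every vector $a$.

We have $R=F^TF$, where the rows of $F$ are the vectors $\sqrt\delta\,e_j$ for $j\le n$, the vectors $a\in T$, and the vectors $\sqrt{\delta\eps/L}\,\langle a,e_j\rangle e_j$ for $a\in T$ and $j$ in the support of $a$. Now apply Lemma~\ref{lem: sketch} to $Y=FZ$.

A product $Y^Tg=ZF^Tg$ requires $O(q)$ multiplications by matrices with $O(Lm/\eps)$ non-zero entries. These entries are dyadic rationals with $O(\log(m\Lambda/\delta))$ bits. In exact arithmetic all intermediate numbers therefore have $O(q\log(m\Lambda/\delta))$ bits. Since $q=\Lambda^{O(1/\eps^2)}$, the computation is fast.
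\end{proof}

\subsection{Sampling and filtering}

\begin{proposition}\label{prop: selection}
There is a fast computation of a random list $T$ of $O(m/\eps)$ rows such that
\[ \ell_T(a_i)\le8\tau\ \text{ for all $i$}\qquad\text{and}\qquad\E|T|\le(1+5\eps)r.\]
\end{proposition}

\begin{proof}
Put $b_1=1/\eps$ and $b_{j+1}=\lfloor(1+\eps)b_j\rfloor$. Let $s$ be the first index with $b_s\ge N$. Since $b_{j+1}\ge(1+\eps/2)b_j$, we have $s=O(\eps^{-1}\log m)$ and $b_1+\dots+b_s=O(m/\eps)$.

We start with the empty list $T$ and with $U_1=\{1,\dots,N\}$. For $j=1,\dots,s$ we perform the following round.
\begin{enumerate}
\item Draw $b_j$ indices from $\{1,\dots,N\}$, one after another, independently and uniformly. Whenever the drawn index $i$ lies in $U_j$, append $a_i$ to $T$.
\item Apply Lemma~\ref{lem: scores} to the current list, and put $U_{j+1}=\{i\in U_j\mid\tilde\ell_i>2\tau\}$.
\end{enumerate}
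After the last round we append $a_i$ for all $i\in U_{s+1}$. This computation is fast. A row has score at most $8\tau$ when its index is filtered out, and scores never increase. All other rows end up in $T$ and have score at most $1$. This proves the first assertion.

Call a draw in round $j$ \emph{good} if the drawn index $i$ lies in $U_j$ and $\ell_S(a_i)>\tau$, where $S$ is the list immediately before this draw. Let $g$ be the total number of good draws, and put $u_j=\E|U_j|/N$. Conditioned on the past, a draw in round $j$ is good with probability
\[ \frac1N\bigl|\{i\in U_j\mid\ell_S(a_i)>\tau\}\bigr|.\]
This set always contains $U_{j+1}$, because the rows indexed by $U_{j+1}$ still have score greater than $\tau$ at the end of the round. Hence $\E g\ge\sum_{j=1}^sb_ju_{j+1}$. Using $b_{j+1}\le(1+\eps)b_j$ and $N\le b_s$, we obtain
\begin{equation}\label{eq: waste}
\E|T|=\sum_{j=1}^sb_ju_j+Nu_{s+1}\le b_1+(1+\eps)\E g.
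\end{equation}

Next we bound $g$. Every good draw multiplies $\det R_T$ by at least $\tau$, and the initial value is $\delta^n$. The matrix $B_T$ has rank at most $r$. For the final list, \eqref{eq: D} and \eqref{eq: parameters} therefore yield
\[ \tau^g\le\det(D_T)\det\bigl(\id+\delta^{-1}D_T^{-1/2}B_TD_T^{-1/2}\bigr)\le e^{\eps|T|}(2\Lambda/\delta)^r\le\tau^{\eps|T|+(1+\eps)r}.\]
So $g\le\eps|T|+(1+\eps)r$. We insert this into~\eqref{eq: waste} and use $b_1\le\eps r$ to get
\[ (1-\eps-\eps^2)\,\E|T|\le(1+3\eps+\eps^2)r.\]
Since $\eps\le1/64$, the second assertion follows.
\end{proof}

\subsection{Removing the heavy columns}

Let $T$ be the list from Proposition~\ref{prop: selection}. We call the $j$-th column \emph{heavy} if $(B_T)_{jj}>L/\eps$. Let $C$ be the integer matrix whose rows are the members of $T$, with the heavy columns deleted.

\begin{lemma}\label{lem: truncation}
We have $\|C\|^2\le\Lambda$ and $|T|\ge(1-2\eps)r$. The number $x$ of eigenvalues of $CC^T$ in $[0,\Lambda^{-1/\eps}]$ satisfies $\E x\le9\eps r$.
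\end{lemma}

\begin{proof}
As in~\eqref{eq: D} we have $C^TC\le L\diag(C^TC)\le\Lambda\id$. Since $\tr B_T\le L|T|$, the number $h$ of heavy columns is at most $\eps|T|$.

Let $W\subset\R^n$ be spanned by $T$ and by the unit vectors of the heavy columns. Then $\dim W=\rk(C)+h$. A vector $v\in W^\perp$ satisfies $B_Tv=0$ and is supported on coordinates where $D_T$ is at most $2$. So $v^TR_Tv\le2\delta\|v\|^2$. By the Cauchy--Schwarz inequality, every row $a_i$ satisfies
\[ \langle a_i,v\rangle^2\le\ell_T(a_i)\cdot v^TR_Tv\le16\tau\delta\|v\|^2=16\theta\|v\|^2.\]
Hence $\dist(a_i,W)^2\le(2L)^{-1/\eps}$ by~\eqref{eq: parameters}. Lemma~\ref{lem: width}, applied to $r$ independent rows, gives
\[ \rk(C)\ge(1-\eps)r-\eps|T|.\]
Since $|T|\ge\rk(C)$, this implies $|T|\ge(1-2\eps)r$. Finally, Lemma~\ref{lem: lueck} and $\rk(C)\le r$ show that
\[ x\le|T|-\rk(C)+\eps r\le(1+\eps)|T|-(1-2\eps)r.\]
Taking expectations, we find $\E x\le(8\eps+5\eps^2)r\le9\eps r$.
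\end{proof}

\section{Removing the small eigenvalues}\label{sec: deletion}

We now condition on $C$ and put $t=|T|$. Note that $t=O(m^2)$. For a positive semidefinite matrix $G$, let $n_G(\eta)$ denote the number of its eigenvalues in $[0,\eta]$.

\subsection{One round of deletions}

We use the following inequality of Tropp~\cite[Lemma~3.4]{tropp}. If $X_1,\dots,X_k$ are independent bounded random symmetric matrices, then
\begin{equation}\label{eq: tropp}
\E\tr\exp\Bigl(\sum_iX_i\Bigr)\le\tr\exp\Bigl(\sum_i\log\E e^{X_i}\Bigr).
\end{equation}

\begin{lemma}\label{lem: round}
Let $G$ be a principal submatrix of $\Lambda^{-1}CC^T$. Let $\eta,\gamma\in(0,1)$ be powers of $2$, and let $K$ be a positive integer. One can choose a random set $S$ of indices such that the principal submatrix $G'$ of $G$ on the complement of $S$ satisfies
\[ \E\,n_{G'}(\gamma\eta/8)\le e^{-K/8}n_G(\eta),\qquad\E|S|\le\gamma t+16K\bigl(n_G(\eta)+1/m\bigr).\]
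This takes time $\tO(m)\cdot(\Lambda K/\gamma\eta)^{O(1)}$.
\end{lemma}

\begin{proof}
The spectrum of $G$ lies in $[0,1]$. Consider the integer polynomial
\[ f(\lambda)=\sum_{k\le3q\eta/4}\binom qk\lambda^k(1-\lambda)^{q-k},\]
which maps $[0,1]$ to itself. By Chernoff's bounds, $f\ge1-e^{-q\eta/24}$ on $[0,\eta/2]$ and $f\le e^{-q\eta/32}$ on $[\eta,1]$. Let $P$ be the spectral projection of $G$ for $[0,\eta/2]$, and put $Y=f(G)$. For a suitable $q=O(\eta^{-1}\log m)$ we have
\[ P\le4Y^2,\qquad\tr Y^2\le n_G(\eta)+1/m.\]
Lemma~\ref{lem: sketch} provides estimates $y_i$ of $\|Ye_i\|^2$. We put the indices $i$ into $S$ independently, with probabilities
\[ p_i=\min\{1,\gamma+8Ky_i\}.\]
The bound on $\E|S|$ follows from $\sum_iy_i\le2\tr Y^2$. The bound on the running time follows by applying $Y$ with Horner's scheme in exact arithmetic. The projection $P$ is never computed.

Let $V$ be the range of $P$, and put $v_i=Pe_i$. Then $\sum_iv_iv_i^T=\id_V$ and $\|v_i\|^2\le8y_i$. On $V$ we consider
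\[ H=\sum_{i\in S}p_i^{-1}v_iv_i^T.\]
We write $-KH=\sum_iX_i$, where $X_i=-Kp_i^{-1}v_iv_i^T$ for $i\in S$ and $X_i=0$ otherwise. With $\beta=1-1/e$ we claim that
\[ \log\E e^{X_i}\le-\beta Kv_iv_i^T.\]
This is clear if $p_i=1$. If $p_i<1$, then $K\|v_i\|^2\le p_i$, so the spectrum of $X_i$ lies in $[-1,0]$. On this interval $e^\lambda\le1+\beta\lambda$. Hence $\E e^{X_i}\le\id_V-\beta Kv_iv_i^T$, and the claim follows from $\log\lambda\le\lambda-1$.

By~\eqref{eq: tropp} we get $\E\tr e^{-KH}\le e^{-\beta K}\dim V$. Each eigenvalue of $H$ in $[0,1/2]$ contributes at least $e^{-K/2}$ to this trace. Since $\beta-1/2>1/8$ and $\dim V\le n_G(\eta)$, we conclude that
\[ \E\,n_H(1/2)\le e^{-K/8}n_G(\eta).\]

It remains to show that $n_{G'}(\gamma\eta/8)\le n_H(1/2)$. Let $V'$ be the spectral subspace of $G'$ for $[0,\gamma\eta/8]$, with its vectors extended by zero on $S$. Let $z\in V'$ be a unit vector, and write $z=u+w$ with $u=Pz$. From
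\[ \tfrac\eta2\|w\|^2\le z^TGz\le\gamma\eta/8\]
we obtain $\|w\|^2\le\gamma/4$ and $\|u\|^2\ge3/4$. For $i\in S$ we have $z_i=0$, so $\langle u,v_i\rangle=u_i=-w_i$. Since $p_i\ge\gamma$, it follows that
\[ u^THu=\sum_{i\in S}p_i^{-1}w_i^2\le\tfrac14\le\tfrac13\|u\|^2.\]
Thus $P$ maps $V'$ injectively onto a subspace on which $H$ is at most $1/3$ as a quadratic form. The min-max principle gives $\dim V'\le n_H(1/2)$.
\end{proof}

\subsection{Iteration}

A single round with $K$ of order $\log m$ removes all small eigenvalues, but it may delete $x\log m$ rows, which is too many. We avoid this loss by letting $K$ grow gradually.

\begin{proposition}\label{prop: deletion}
There is a fast computation that deletes at most $\eps t+O(x+1)$ rows of $C$ in expectation, such that with high probability the remaining matrix $C'$ satisfies
\[ C'C'^T\ge\frac{\Lambda^{-O(1/\eps)}}{\log m}\,\id.\]
\end{proposition}

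\begin{proof}
Let $K^*=\lceil c\log m\rceil$ for a large constant $c\ge128$. Define
\[ K_1=128,\qquad K_{j+1}=\min\bigl\{\lfloor e^{K_j/16}\rfloor,K^*\bigr\},\]
and let $s$ be the first index with $K_s=K^*$. Up to this index the sequence is strictly increasing. It grows like a tower of exponentials, so $s=O(\log^*m)$. Choose a power $\gamma$ of $2$ with $\eps/(2s)<\gamma\le\eps/s$.

We start with $G_1=\Lambda^{-1}CC^T$ and $\eta_1=\Lambda^{-1-1/\eps}$. For $j=1,\dots,s$ we apply Lemma~\ref{lem: round} to $G_j,\eta_j,\gamma,K_j$. We call the resulting matrix $G_{j+1}$ and put $\eta_{j+1}=\gamma\eta_j/8$.

The numbers $x_j=\E\,n_{G_j}(\eta_j)$ satisfy $x_1=x$ and $x_{j+1}\le e^{-K_j/8}x_j$. Hence $K_{j+1}x_{j+1}\le e^{-K_j/16}x$, and so $\sum_{j=1}^sK_jx_j\le129x$. The expected number of deleted rows is therefore at most
\[ s\gamma t+16\sum_{j=1}^sK_j(x_j+1/m)\le\eps t+O(x+1).\]

Further, $x_{s+1}\le e^{-K^*/8}t$. By Markov's inequality, with high probability $G_{s+1}$ has no eigenvalue in $[0,\eta_{s+1}]$. Finally,
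\[ \frac{\eta_1}{\eta_{s+1}}\le\Bigl(\frac{16s}{\eps}\Bigr)^s\le\exp\bigl(s\log(16s)+s^2+\log^2(1/\eps)\bigr)\le2^{O(1/\eps)}\log m,\]
because $s=O(\log^*m)$. This gives the lower bound on $C'C'^T=\Lambda G_{s+1}$. It also shows that every round is fast.
\end{proof}

\subsection{Conclusion of the proofs}\label{sub: conclusion}

\begin{proof}[Proof of Theorem~\ref{thm: short}]
We may assume Setup~\ref{setup}. Compute $T$ by Proposition~\ref{prop: selection}, form $C$, and apply Proposition~\ref{prop: deletion}. With high probability the eigenvalues of $C'C'^T$ lie between $\Lambda^{-O(1/\eps)}/\log m$ and $\Lambda$. In this case no row is repeated, and $C'$ is a $\kappa$-regular submatrix.

By Lemma~\ref{lem: truncation}, the matrix $C$ has at least $(1-2\eps)r$ rows. The expected number of deleted rows is at most
\[ \eps\,\E|T|+O(\E x+1)=O(\eps r).\]
By Markov's inequality, $C'$ has $(1-O(\eps))r$ rows with probability at least $1/2$. We repeat the whole procedure $O(\log m)$ times and keep the output with the most rows. With high probability all outputs are $\kappa$-regular and one of them is large enough. By Remark~\ref{rem: ideal}, the same holds for the actual algorithm.
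\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $r=\rk(A)$. Choose greedily a maximal set of non-zero entries in distinct rows and distinct columns. Let $\nu$ be its size, and let $I_0$ and $J_0$ be its sets of rows and columns. We claim that
\begin{equation}\label{eq: matching}
\nu\le4dr.
\end{equation}
Order the submatrix on $I_0\times J_0$ so that the chosen entries form its diagonal. It has at most $(2d-1)\nu$ other non-zero entries. These define a graph on $\nu$ vertices of average degree at most $4d-2$. By Tur\'an's theorem this graph has an independent set of size at least $\nu/(4d-1)$. Such a set gives an invertible diagonal submatrix, which proves~\eqref{eq: matching}.

First we reduce the number of columns. By maximality, every column outside $J_0$ is supported on $I_0$. If $q$ of these columns have more than $2d$ non-zero entries, then $2dq\le d(\nu+q)$, so $q\le\nu$. The other columns outside $J_0$ have squared length at most $2dM^2$. We apply Theorem~\ref{thm: short} to them, viewed as rows, and discard those that are not selected. The selected ones are independent and supported on $I_0$, so there are at most $\nu$ of them. The resulting submatrix $A'$ of $A$ has at most $3\nu$ columns and rank at least $(1-\eps)r$.

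Now put $k=d+12d^2/\eps$. If $p$ rows of $A'$ have more than $k$ non-zero entries, then $kp\le d(p+3\nu)$. By~\eqref{eq: matching} this implies $p\le\eps\nu/(4d)\le\eps r$. We delete these rows and apply Theorem~\ref{thm: short} with $L=kM^2$. We obtain a regular submatrix with at least $(1-\eps)(1-2\eps)r\ge(1-3\eps)r$ rows. Replacing $\eps$ by $\eps/3$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: general}]
Let $r=\rk(A)$.

\noindent (i) For $\rho=m,m/2,m/4,\dots$ we do the following. We delete from $A$ the rows with more than $m/(\eps\rho)$ non-zero entries; there are at most $\eps\rho$ of them. Then we apply Theorem~\ref{thm: short} with $L=M^2m/(\eps\rho)$. This gives at least $(1-\eps)(r-\eps\rho)$ independent rows. We stop as soon as we have found at least $\rho$ rows.

We stop at the latest when $\rho\le r/4$. So $\rho>r/8$ throughout, which gives the bounds on $\kappa$ and on the running time. When we stop we have $\rho\le r$, so we have found at least $(1-\eps)^2r$ rows. Replace $\eps$ by $\eps/2$.

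\noindent (ii) Let $k=\lceil m^{1-2\alpha}\rceil$. By~\cite[Theorem~1.1]{ckl}, the minimum of $k$ and the rank can be computed over any field by a randomised algorithm with $O(km)$ field operations. We work modulo a random prime below a large fixed power of $m$. This preserves the rank with high probability, since a non-zero minor has absolute value at most $(mM)^m$. After $O(\log m)$ repetitions we know $\min\{r,k\}$ with high probability, in time $\tO(m^{2-2\alpha})$.

If $r<k$ we are done. Otherwise $Mm/r\le m^{3\alpha}$, and (i) applies with
\[ \kappa\le(m^{3\alpha}/\eps)^{c_0/\eps^2}=O(m^{1/2}).\]
This takes time $\tO(m^{3/2})$.
\end{proof}

\section{Applications}\label{sec: applications}

\subsection{Betti numbers}

\begin{proof}[Proof of Corollary~\ref{cor: betti}]
The boundary matrix $\partial_j$ has entries in $\{0,\pm1\}$, with at most $j+1$ non-zero entries in each column. So it is uniformly $(j+1)$-sparse, whatever the vertex degrees are. Let $r_j$ be the number of rows that Theorem~\ref{thm: main} finds for $\partial_j$, and put $b=f_k-r_k-r_{k+1}$. The assertion follows from
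\[ f_k-\beta_k=\rk(\partial_k)+\rk(\partial_{k+1}).\qedhere\]
\end{proof}

\subsection{Linear systems}

One can satisfy most of the equations of a sparse system in nearly linear time, however ill conditioned the system is.

\begin{corollary}
Let $A$ be an invertible, uniformly $d$-sparse $n\times n$ matrix, and let $\kappa$ be as in Theorem~\ref{thm: main}. In time $\tO(\kappa m)$ one finds, with high probability, a set $I$ of at least $(1-\eps)n$ rows with the following property. For every $b\in\R^n$ and $\zeta\in(0,1/2)$, a vector $z$ with
\[ \|(Az-b)_I\|\le\zeta\|b\|\]
can be computed with $\tO(\kappa^2m\log(1/\zeta))$ arithmetic operations.
\end{corollary}

\begin{proof}
Let $C$ be the submatrix from Theorem~\ref{thm: main}, and let $I$ be its set of rows. The matrix $X=\id-\kappa^{-1}CC^T$ has norm at most $1-(\kappa^2\log m)^{-1}$. Put
\[ z=\kappa^{-1}C^T\sum_{j=0}^{q-1}X^jb_I,\qquad q=\lceil\kappa^2\log m\,\log(1/\zeta)\rceil,\]
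and extend $z$ by zero to the remaining columns. Then $(Az-b)_I=-X^qb_I$.
\end{proof}

We make no claim about the residual outside $I$. So there is no conflict with the conditional lower bounds in~\cite{bv}, which concern the norm of the whole residual.

\subsection{Generic rank and rigidity}

\begin{corollary}\label{cor: generic}
Fix $d$, $k$, $M$ and $\eps$. Consider a uniformly $d$-sparse matrix with $m$ non-zero entries, each an integer polynomial of degree at most $k$ whose coefficients have absolute values summing to at most $M$. Let $r$ be its rank over the field of rational functions. In time $\tO(m)$ one finds, with high probability, at least $(1-\eps)r$ rows that are independent over this field.
\end{corollary}

\begin{proof}
We may assume $k\ge1$. Substitute independent uniform elements of $\{1,\dots,s\}$ for the variables, where $s=\lceil k/\eps\rceil$. The result is a uniformly $d$-sparse integer matrix with entries bounded by $Ms^k$.

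Fix a non-zero $r\times r$ minor. It has degree at most $kr$. If the rank drops to $r-j$ at the chosen point, then the minor vanishes there to order at least $j$. By the Schwartz--Zippel lemma with multiplicities~\cite{dkss}, the expected order of vanishing of a non-zero polynomial of degree $D$ at such a random point is at most $D/s$. So the rank drops by at most $2\eps r$ with probability at least $1/2$.

Rows that are independent after the substitution are independent over the field of rational functions. Apply Theorem~\ref{thm: main} to $O(\log m)$ independent substitutions, keep the largest output, and replace $\eps$ by $\eps/3$.
\end{proof}

The rigidity matrix of a graph in $\R^D$ has one row for each edge $uv$, with $2D$ non-zero entries of the form $\pm(x_{u,i}-x_{v,i})$. Hence Corollary~\ref{cor: generic} applies to it.

\begin{corollary}
Fix $D$ and $\eps$. Given any graph with $m$ edges, one finds in time $\tO(m)$, with high probability, an independent set of its generic $D$-dimensional rigidity matroid whose size is at least $1-\eps$ times the maximum.
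\end{corollary}

\begin{thebibliography}{99}

\bibitem{bv} M.~Bafna and N.~Vyas, \emph{Optimal fine-grained hardness of approximation of linear equations}, Proc. ICALP 2021, arXiv:2106.13210.

\bibitem{bt} J.~Bourgain and L.~Tzafriri, \emph{Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. \textbf{57} (1987), 137--224.

\bibitem{ckl} H.~Y.~Cheung, T.~C.~Kwok, and L.~C.~Lau, \emph{Fast matrix rank algorithms and applications}, J. ACM \textbf{60} (2013), Art.~31, arXiv:1203.6705.

\bibitem{cmp} M.~B.~Cohen, C.~Musco, and J.~Pachocki, \emph{Online row sampling}, Proc. APPROX/RANDOM 2016.

\bibitem{dkss} Z.~Dvir, S.~Kopparty, S.~Saraf, and M.~Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013), 2305--2328.

\bibitem{elek} G.~Elek, \emph{Betti numbers are testable}, Fete of combinatorics and computer science, Bolyai Soc. Math. Stud., vol.~20, 2010, arXiv:0907.5302.

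\bibitem{friedman} J.~Friedman, \emph{Computing Betti numbers via combinatorial Laplacians}, Algorithmica \textbf{21} (1998), 331--346.

\bibitem{kmvv} R.~Kumar, B.~Moseley, S.~Vassilitskii, and A.~Vattani, \emph{Fast greedy algorithms in MapReduce and streaming}, Proc. SPAA 2013.

\bibitem{lueck} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{mnsuw} C.~Musco, P.~Netrapalli, A.~Sidford, S.~Ubaru, and D.~P.~Woodruff, \emph{Spectrum approximation beyond fast matrix multiplication: algorithms and hardness}, Proc. ITCS 2018, arXiv:1704.04163.

\bibitem{pst} H.~D.~Petersen, R.~Sauer, and A.~Thom, \emph{$L^2$-Betti numbers of totally disconnected groups and their approximation by Betti numbers of lattices}, J. Topol. \textbf{11} (2018), 257--282.

\bibitem{ss-sparse} D.~A.~Spielman and N.~Srivastava, \emph{Graph sparsification by effective resistances}, SIAM J. Comput. \textbf{40} (2011), 1913--1926.

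\bibitem{ss-restricted} D.~A.~Spielman and N.~Srivastava, \emph{An elementary proof of the restricted invertibility theorem}, Israel J. Math. \textbf{190} (2012), 83--91.

\bibitem{tropp} J.~A.~Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{wiedemann} D.~H.~Wiedemann, \emph{Solving sparse linear equations over finite fields}, IEEE Trans. Inform. Theory \textbf{32} (1986), 54--62.

\end{thebibliography}
\end{document}
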